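\documentclass[11pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\TV}{\mathrm{TV}}

\title{Sharp moment comparison bounds for\\ Boolean and Gaussian polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every polynomial of degree at most $k$ on the discrete cube
satisfies $\|f\|_q\le(2q/p-1)^{k/2}\|f\|_p$ for $1\le p<q<\infty$. The
coefficients may lie in any Banach space, and the base $\sqrt{2q/p-1}$ is
optimal for every $p$ and $q$. In particular, the smallest $B$ for which
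$\|f\|_2\le B^k\|f\|_1$ always holds is $\sqrt3$. The classical bound is
$e$, later lowered to $2.69076$. For Gaussian polynomials, the same sharp
inequality holds for all $0<p<q<\infty$. We deduce that the smallest
probability with which a nonconstant polynomial of degree $k$ exceeds its
mean is $\exp(-k+O(k^{1/3}))$. We also identify the constant in the
comparison of Hellinger and total variation distances between Gaussian
location mixtures. It was known to lie between $0.33$ and $2$, and it
equals $\log3$.
\end{abstract}

\section{Introduction}

Let $x=(x_1,\dots,x_n)$ be uniformly distributed on $\{-1,1\}^n$ and, for
$k\ge1$, let $\PP_{n,k}$ be the space of functions
\begin{equation}\label{class}
f(x)=\sum_{S\subseteq\{1,\dots,n\},\ |S|\le k}a_Sx^S,
\qquad x^S:=\prod_{i\in S}x_i,
\end{equation}
with real coefficients. Write $\|f\|_p:=(\E|f(x)|^p)^{1/p}$. A basic fact
in the analysis of Boolean functions is that all these norms are
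equivalent on $\PP_{n,k}$, with constants that do not depend on $n$. We
study the best such constants,
\[
M_k(p,q):=\sup_{n\ge1}\ \sup_{0\ne f\in\PP_{n,k}}\frac{\|f\|_q}{\|f\|_p},
\qquad 1\le p<q<\infty .
\]
They grow exponentially with $k$, and the problem is to find the base of
the exponential.

The answer is classical for $p=2$. Bonami's hypercontractive inequality
\cite{Bonami} gives $M_k(2,q)\le(q-1)^{k/2}$, and Hermite polynomials show
that this base cannot be lowered (see \cite{LC}). The proof inverts the
noise operator on $\PP_{n,k}$ by orthogonality, so it is tied to $L^2$.

The most studied of the other cases is $p=1$, $q=2$, which is Khintchine's
inequality for polynomials. The question of its best constant is asked in
\cite{MO} and studied in \cite{EI}. H\"older's inequality and the bound on
$M_k(2,4)$ give $M_k(1,2)\le3^k$, and optimizing this argument gives the
textbook bound $e^k$ (\cite[Chapter 5]{Janson}, \cite[Theorem 9.22]{OD}).
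The best result known to us is due to Eskenazis and Ivanisvili \cite{EI},
who combined complex hypercontractivity with conformal mapping to prove
\begin{equation}\label{EI.bound}
M_k(1,2)\le(2.69076)^k .
\end{equation}
They also treat $1<p<q$. For coefficients in a general Banach space, their
bound is the $k$th Chebyshev polynomial evaluated at $\sqrt{(q-1)/(p-1)}$.

We determine the base for every pair $p,q$. Theorem \ref{cube} shows that
\begin{equation}\label{main.intro}
(k+1)^{-C_{p,q}}\left(\frac{2q}{p}-1\right)^{k/2}\le M_k(p,q)\le
\left(\frac{2q}{p}-1\right)^{k/2}.
\end{equation}
Thus $2.69076$ in \eqref{EI.bound} can be replaced by $\sqrt3$ and by no
smaller number. The upper bound holds for coefficients in any Banach
space. For polynomials in Gaussian variables it also holds when $p<1$
(Theorem \ref{gauss}).

Our extremal example resembles a construction from minimax density estimation. Kim
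and Guntuboyina \cite{KG}, extending Kim \cite{Kim}, perturb a Gaussian
mixing density by a Gaussian times a \emph{dilated} Hermite polynomial.
They tune the dilation so that the resulting perturbation of the mixture
is a Hermite function, which is bounded uniformly in the degree. Here
the same tuning serves a different purpose. If the Hermite polynomial $H_k$
is dilated so that it becomes a Hermite function under the weight of the
Gaussian $L^p$ norm, then its $L^q$ norm is exponentially larger than its
$L^p$ norm. This gives the lower bound in \eqref{main.intro}. The upper
bound, which is the main part of the result, needs a new argument, and we
model it on the shape of this example.

There are two applications. The first concerns the standard estimate
$\pr(f>\E f)\ge\frac14e^{-2k}$ for nonconstant $f\in\PP_{n,k}$
\cite[Theorem 9.24]{OD}. Theorem \ref{onesided} shows that the correct
exponent is $k$ in place of $2k$.

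The second concerns Gaussian location mixtures with compactly supported
mixing measures. Jia, Polyanskiy and Wu \cite{JPW} asked whether the
Hellinger and total variation distances are comparable on this class. Jung
and Gao \cite{JG} showed that they are not. The largest Hellinger distance
compatible with total variation $t$ is $t^{1-a/\log\log(1/t)}$, where they
prove $a\le2+o(1)$ and give examples with $a\ge0.33$. (See also \cite{LM}
on dimension-free comparisons of divergences between such mixtures.)
Theorem \ref{tvh} shows that $a\to\log3$, and Theorem \ref{robust} gives
the resulting minimax risk for density estimation under contamination.

We do not find $M_k(p,q)$ exactly for fixed $k$. Nor do we settle the
separate problem for homogeneous polynomials, where the ratio
$\|f\|_2/\|f\|_1$ is known to be at most $e^{k/2}$ \cite{LC,IT} and can be
as large as $2^{k/2}$.

Section \ref{sec:main} states the five theorems and describes the idea
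behind each proof. Section \ref{sec:proofs} contains the proofs, preceded
by the facts on Hermite polynomials, harmonic measure and relative entropy
that they require.

\section{Main Results}\label{sec:main}

Throughout, $(\BB,|\cdot|)$ is a real or complex Banach space, and
$\|f\|_p=(\E|f|^p)^{1/p}$ also for $\BB$-valued $f$. We begin with the
cube.

\begin{theorem}\label{cube}
Let $1\le p<q<\infty$. Every $f$ of the form \eqref{class} with
coefficients in $\BB$ satisfies
\begin{equation}\label{cube.eq}
\|f\|_q\le\left(\frac{2q}{p}-1\right)^{k/2}\|f\|_p .
\end{equation}
Conversely, there is a constant $C_{p,q}$ such that
$M_k(p,q)\ge(k+1)^{-C_{p,q}}(2q/p-1)^{k/2}$ for all $k\ge1$.
\end{theorem}

The lower bound comes from the polynomial $H_k(\sqrt{2/p}\,x)$ and the
central limit theorem. Put $r=(2q/p-1)^{-1/2}$. The Gaussian $L^p$ mass of
this polynomial lies essentially on $[-a,a]$ with $a=\sqrt{2pk}$, while
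its $L^q$ mass lies near the point $a(r+1/r)/2$. The map
$z\mapsto a(z+1/z)/2$ sends the unit circle to the interval and $r$ to the
point. This suggests proving the upper bound for families of functions
that depend holomorphically on $z$, comparing the $L^q$ norm at $z=r$ with
the $L^p$ norms on the circle. In this form the inequality can be proved
by induction on $n$.

Encoding the degree as the order of a pole is the classical
Bernstein--Walsh device, which \cite{EI} applies to the noise parameter.
The new step is to deform each coordinate separately, in a way that
depends on the distribution of the mass of $|f|^q$. This reduces the pair
$(p,q)$ to Bonami's two-point inequality for the pair $(2,2q/p)$.

Some restriction on $p$ is necessary. The indicator of a subcube has
$\|f\|_q/\|f\|_p=2^{k(1/p-1/q)}$, which violates \eqref{cube.eq} when
$p<\log2$ and $q$ is close to $p$. Our second result shows that there is
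no such restriction for the Gaussian measure.

\begin{theorem}\label{gauss}
Let $0<p<q<\infty$ and $d\ge1$, and take norms with respect to the
standard Gaussian measure on $\rr^d$. Then \eqref{cube.eq} holds for every
polynomial $f:\rr^d\to\BB$ of total degree at most $k$. It is optimal up
to a factor $(k+1)^{C_{p,q}}$, already for $d=1$ and $\BB=\rr$.
\end{theorem}

For $d=1$, and up to factors polynomial in $k$, such an estimate belongs
to weighted potential theory \cite{ST}. To remove these factors and the
dependence on $d$, we run the one-dimensional argument along a random
line, whose direction is given by the F\"ollmer drift of the measure with
density proportional to $|f|^q$.

Next let $\beta_k$ be the infimum of $\pr(f>\E f)$ over all $n$ and all
nonconstant $f\in\PP_{n,k}$.

\begin{theorem}\label{onesided}
There is a universal constant $C$ such that, for all $k\ge1$,
\[
\exp\left(-k-2k^{1/3}\right)\le\beta_k\le\exp\left(-k+Ck^{1/3}\right).
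\]
\end{theorem}

The lower bound uses Theorem \ref{cube} with $p=1$ and $q=1+k^{-1/3}$. For
the upper bound we take a polynomial of mean zero that is positive only
beyond the largest zero of a Hermite polynomial.

We turn to mixtures. Let $\phi$ be the standard normal density, in the
dimension given by the context. For $K>0$, let $\FF_d(K)$ consist of the
densities $f_G=\phi*G$, where $G$ is a probability measure on the
Euclidean ball of radius $K$ about the origin of $\rr^d$. With
$h^2(f,g):=\int(\sqrt f-\sqrt g)^2$ and $\TV(f,g):=\frac12\int|f-g|$,
define
\[
\Delta_{d,K}(t):=\sup\left\{h(f,g):f,g\in\FF_d(K),\ \TV(f,g)\le t\right\}.
\]

\begin{theorem}\label{tvh}
Fix $K>0$. As $t\downarrow0$, uniformly in $d\ge1$,
\[
\Delta_{d,K}(t)=t^{\,1-\frac{\log3+o(1)}{\log\log(1/t)}} .
\]
\end{theorem}

For the upper bound we follow the truncation argument of Jung and Gao
\cite{JG} and insert Theorem \ref{gauss}. For the lower bound we take the
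perturbation used in the proof of \cite[Theorem 2.1]{KG} and let the
variance of its Gaussian factor shrink as the degree grows. It can then be
cut off at $\pm K$ with negligible error.

Finally, suppose that $N$ independent observations are drawn from
$(1-\epsilon)f+\epsilon Q$, where $f\in\FF_d(K)$ and $Q$ is an arbitrary
probability measure. The minimax risk in this model is
\[
R_N(\epsilon):=\inf_{\hat f}\ \sup_{f,Q}\ \E\,h^2(\hat f,f).
\]

\begin{theorem}\label{robust}
Fix $d$ and $K$. As $\epsilon\downarrow0$, uniformly in
$N\ge\epsilon^{-3}$,
\[
R_N(\epsilon)=\epsilon^{\,2-\frac{2\log3+o(1)}{\log\log(1/\epsilon)}} .
\]
\end{theorem}

This form of the rate, with an undetermined constant in place of $2\log3$,
was found in \cite{JG}. As there, the proof reduces the risk to the
modulus $\Delta_{d,K}$.

\section{Proofs}\label{sec:proofs}

\subsection{Preliminaries}\label{prelims}

Below, $Z$ is a standard normal variable and $\phi_s$ is the centered
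univariate normal density with variance $s$. The letter $C$ denotes
constants that do not depend on $k$ and may change from line to line.

The Hermite polynomials are $H_k:=(-1)^k\phi^{(k)}/\phi$, and we write
\[
\psi_k(y):=\frac{H_k(y)}{\sqrt{k!}}\,e^{-y^2/4}
\]
for the Hermite functions. The $H_k$ are orthogonal for the weight $\phi$,
with $\E H_k(Z)^2=k!$, and they satisfy $yH_k=H_{k+1}+kH_{k-1}$.
Cram\'er's inequality \cite[8.954]{GR} states that
\begin{equation}\label{cramer}
|\psi_k(y)|\le1.09\qquad\text{for all $k$ and $y$.}
\end{equation}
The generating function $\sum_kH_k(y)w^k/k!=e^{wy-w^2/2}$ gives
\begin{equation}\label{smooth}
\E H_k(a+\sigma Z)=(1-\sigma^2)^{k/2}
H_k\left(\frac{a}{\sqrt{1-\sigma^2}}\right),\qquad0\le\sigma<1 .
\end{equation}
All zeros of $H_k$ are real, and the largest one is
\begin{equation}\label{zero}
\xi_k=2\sqrt k+O(k^{-1/6})
\end{equation}
by \cite[Theorem 6.32]{Szego}. For fixed $\tau>0$, the Plancherel--Rotach
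formula \cite[Theorem 8.22.9]{Szego} gives
\begin{equation}\label{PR}
\log\psi_k\left(\sqrt{4k+2}\,\cosh\tau\right)
=k(\tau-\sinh\tau\cosh\tau)+O(\log k).
\end{equation}
We need the following two consequences.

\begin{lemma}\label{hermite}
Fix $p>0$ and $0<\rho<1$. For all large $k$ we have
$\int|\psi_k|^p\le k^C$, and there is an interval
$J_k\subset[0,C\sqrt k]$ of length $k^{-1/2}$ such that
\begin{equation}\label{peak}
\frac{H_k(y)}{\sqrt{k!}}\,e^{-\rho y^2/4}\ge
k^{-C}\left(\frac2\rho-1\right)^{k/2}\qquad\text{for }y\in J_k .
\end{equation}
\end{lemma}

\begin{proof}
The recurrence and orthogonality show that
$\int(1+y^2)^j\psi_k^2(y)\,dy=O(k^j)$ for each fixed integer $j\ge0$. For
$p\ge2$, the first claim follows from the case $j=0$ and \eqref{cramer}.
For $p<2$, take $j>2/p$ and use H\"older's inequality:
\[
\int|\psi_k|^p\le\left(\int(1+y^2)^j\psi_k^2(y)\,dy\right)^{p/2}
\left(\int(1+y^2)^{-jp/(2-p)}dy\right)^{1-p/2}.
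\]
For the second claim, define $\tau>0$ by $e^{2\tau}=2/\rho-1$, so that
$\rho\cosh\tau=e^{-\tau}$. Put $y_k=\sqrt{4k+2}\,\cosh\tau$ and
$J_k=[y_k,y_k+k^{-1/2}]$. By \eqref{PR}, the logarithm of the left side of
\eqref{peak} at $y_k$ is
\[
k\left(\tau-\sinh\tau\cosh\tau+(1-\rho)\cosh^2\tau\right)+O(\log k)
=k\tau+O(\log k).
\]
The polynomial $H_k$ increases on $J_k$, because $y_k>\xi_k$ for large
$k$. The factor $e^{-\rho y^2/4}$ changes on $J_k$ by a bounded multiple.
This proves \eqref{peak}.
\end{proof}

A real Banach space embeds isometrically into a complex one, so we assume
that $\BB$ is complex. Given $0<p<q$, put
\begin{equation}\label{rzeta}
r:=\left(\frac{2q}p-1\right)^{-1/2}\in(0,1),\qquad
\zeta(z):=\frac{z+1/z}{r+1/r}.
\end{equation}
Then $\zeta(r)=1$, the function $z\zeta(z)$ is a polynomial, and
$\zeta(z)$ is real and lies in $(-1,1)$ when $|z|=1$. Let $\omega$ be the
harmonic measure of the unit circle seen from $r$. If $a$ is a
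$\BB$-valued function holomorphic near the closed unit disc, then
\begin{equation}\label{jensen}
\log|a(r)|\le\int\log|a(z)|\,d\omega(z).
\end{equation}
This is the Poisson--Jensen inequality, applied to the composition of $a$
with a norming functional of $a(r)$. Since $\int z^{\pm2}d\omega=r^2$, we
also have
\begin{equation}\label{zeta2}
\int\zeta^2d\omega=\frac{2r^2}{1+r^2}=\frac pq .
\end{equation}

The only form of hypercontractivity that we use is Bonami's two-point
inequality (\cite{Bonami}, \cite[Chapter 9]{OD}). For $\nu\ge2$ and real
$b$,
\begin{equation}\label{bonami}
\frac{|1+b|^\nu+|1-b|^\nu}{2}\le\left(1+(\nu-1)b^2\right)^{\nu/2}.
\end{equation}
For $p=1$ and $q=2$ we need only $\nu=4$, where \eqref{bonami} reads
$1+6b^2+b^4\le(1+3b^2)^2$.

Lastly, let $D(\mu)$ be the relative entropy of a probability measure
$\mu$ on $\rr^d$ with respect to the standard Gaussian measure. The next
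lemma is due to F\"ollmer; see Lehec \cite[Proposition 1 and
Theorem 2]{Lehec}.

\begin{lemma}\label{follmer}
If $W$ is a standard Brownian motion in $\rr^d$ on a filtered probability
space and $v$ is an adapted drift, then the law $\mu$ of
$W_1+\int_0^1v_t\,dt$ satisfies
\[
D(\mu)\le\frac12\,\E\int_0^1|v_t|^2dt .
\]
For every $\mu$ with $D(\mu)<\infty$, there is such a representation for
which equality holds.
\end{lemma}

\subsection{Proof of Theorem \ref{cube}}\label{sec:cube}

We start with the upper bound. Call a function $F$ \emph{admissible in $n$
variables} if
\[
F(z,x)=\sum_{S\subseteq\{1,\dots,n\}}z^{|S|}a_S(z)\,x^S,
\qquad x\in\{-1,1\}^n,
\]
where each $a_S$ is $\BB$-valued and holomorphic near the closed unit
disc. Admissibility is preserved by sums, and by multiplication with
scalar functions of $z$ that are holomorphic near the closed disc. Write
$F(z)$ for $F(z,\cdot)$. We claim that every admissible $F$ satisfies
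\begin{equation}\label{claim}
\log\|F(r)\|_q\le\int\log\|F(z)\|_p\,d\omega(z).
\end{equation}
If $f$ has degree at most $k$, then $F(z,x)=z^kf(x)$ is admissible, and
\eqref{claim} becomes $r^k\|f\|_q\le\|f\|_p$. This is \eqref{cube.eq}, so
it is enough to prove the claim.

We use induction on $n$. For $n=0$, the claim is \eqref{jensen}. Let
$n\ge1$. We may assume that $F(r)$ is not identically zero. Let $F_+$ and
$F_-$ be the restrictions of $F$ to $x_n=1$ and $x_n=-1$. Both are
admissible in $n-1$ variables, and so is
\begin{equation}\label{difference}
\frac{F_+-F_-}{z}
=2\sum_{S\subseteq\{1,\dots,n-1\}}z^{|S|}a_{S\cup\{n\}}(z)\,x^S .
\end{equation}
Since $\|F(r)\|_q^q$ is the average of $\|F_+(r)\|_q^q$ and
$\|F_-(r)\|_q^q$, there is an $m\in[-1,1]$ with
\begin{equation}\label{mdef}
\|F_\pm(r)\|_q^q=(1\pm m)\|F(r)\|_q^q .
\end{equation}
Put $\lambda_\pm:=(1\pm m)/2$, and choose $c\in[-r,r]$ such that
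\[
\frac{c}{1+c^2}=m\,\frac{r}{1+r^2}.
\]
With this choice, for $|z|=1$,
\begin{equation}\label{factor}
|1\pm cz|^2=1+c^2\pm c\left(z+\frac1z\right)
=(1+c^2)\left(1\pm m\zeta(z)\right).
\end{equation}

As $|c|<1$, the principal branches of $(1\pm cz)^{-2/p}$ are holomorphic
near the closed disc. Define
\[
U_\pm:=(1\pm cz)^{-2/p}F_\pm,\qquad
V_\pm:=\frac{1\pm\zeta(z)}2\,U_++\frac{1\mp\zeta(z)}2\,U_- .
\]
The functions $U_\pm$ are admissible in $n-1$ variables. We check that
$V_\pm$ are admissible too, in spite of the pole of $\zeta$. We have
\[
\frac{U_+-U_-}z=(1+cz)^{-2/p}\,\frac{F_+-F_-}z
+\frac{(1+cz)^{-2/p}-(1-cz)^{-2/p}}z\,F_- .
\]
The first term is admissible by \eqref{difference}. The second is
admissible because its numerator vanishes at $z=0$. Hence
\[
V_\pm=\frac{U_++U_-}2\pm\frac{z\zeta(z)}2\cdot\frac{U_+-U_-}z
\]
is admissible. The induction hypothesis therefore gives
\begin{equation}\label{IH}
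\sum_\pm\lambda_\pm\log\|V_\pm(r)\|_q\le
\int\sum_\pm\lambda_\pm\log\|V_\pm(z)\|_p\,d\omega(z).
\end{equation}
Here and below, a term with $\lambda_\pm=0$ is omitted.

Consider first the right side of \eqref{IH}. For $|z|=1$, each $V_\pm(z)$
is a convex combination of $U_+(z)$ and $U_-(z)$. Since $p\ge1$, the map
$\|\cdot\|_p^p$ is convex, and so
\begin{align*}
\sum_\pm\lambda_\pm\|V_\pm(z)\|_p^p
&\le\frac{1+m\zeta(z)}2\|U_+(z)\|_p^p+\frac{1-m\zeta(z)}2\|U_-(z)\|_p^p\\
&=\frac{\|F_+(z)\|_p^p+\|F_-(z)\|_p^p}{2(1+c^2)}
=\frac{\|F(z)\|_p^p}{1+c^2},
\end{align*}
where the first equality is \eqref{factor}. By concavity of the logarithm,
\begin{equation}\label{right}
\sum_\pm\lambda_\pm\log\|V_\pm(z)\|_p\le
\log\|F(z)\|_p-\frac1p\log(1+c^2).
\end{equation}

Now consider the left side. Since $\zeta(r)=1$, we have
$V_\pm(r)=(1\pm cr)^{-2/p}F_\pm(r)$. Put $\nu:=2q/p$, so that
$(\nu-1)r^2=1$. By \eqref{mdef}, concavity of the logarithm and
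\eqref{bonami}, in this order,
\begin{align}
\sum_\pm\lambda_\pm\log\|V_\pm(r)\|_q
&=\log\|F(r)\|_q-\frac1q\sum_\pm\lambda_\pm
  \log\frac{(1\pm cr)^\nu}{1\pm m}\nonumber\\
&\ge\log\|F(r)\|_q-\frac1q\log\frac{(1+cr)^\nu+(1-cr)^\nu}2\nonumber\\
&\ge\log\|F(r)\|_q-\frac1p\log(1+c^2).\label{left}
\end{align}
When \eqref{right} and \eqref{left} are inserted into \eqref{IH}, the
terms containing $c$ cancel and \eqref{claim} remains. This completes the
induction and proves \eqref{cube.eq}.

We turn to the lower bound. Consider the dilated Hermite polynomial
\[
P_k(x):=\frac{H_k(y)}{\sqrt{k!}},\qquad y:=\sqrt{2/p}\,x .
\]
With $\rho=p/q$, we have
\[
|P_k(x)|^pe^{-x^2/2}=|\psi_k(y)|^p,\qquad
|P_k(x)|^qe^{-x^2/2}
=\left|\frac{H_k(y)}{\sqrt{k!}}\,e^{-\rho y^2/4}\right|^q .
\]
Integrate the first identity over the line and the second over $y\in J_k$.
Lemma \ref{hermite} gives, for all large $k$,
\begin{equation}\label{extremal}
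\frac{\|P_k(Z)\|_q}{\|P_k(Z)\|_p}\ge
k^{-C}\left(\frac{2q}p-1\right)^{k/2}.
\end{equation}
This computation is valid for all $0<p<q$.

Let $S_n:=(x_1+\dots+x_n)/\sqrt n$. Reducing with $x_i^2=1$ shows that
$P_k(S_n)\in\PP_{n,k}$. The variables $S_n$ converge in law to $Z$, and
their moments of each order are bounded in $n$. Hence the $L^p$ and $L^q$
norms of $P_k(S_n)$ converge to those of $P_k(Z)$, and the right side of
\eqref{extremal} is a lower bound for $M_k(p,q)$. As $M_k(p,q)\ge1$, the
finitely many remaining values of $k$ are covered by enlarging $C_{p,q}$.
\qed

\subsection{Proof of Theorem \ref{gauss}}

Let $f\ne0$, and let $\mu$ have density $|f|^q/\|f\|_q^q$ with respect to
the standard Gaussian measure. Then $D:=D(\mu)$ is finite. Take $W$ and
$v$ with equality in Lemma \ref{follmer}, and put $Y:=\int_0^1v_t\,dt$.
Since $W_1+Y$ has law $\mu$, the definition of $D$ gives
\begin{equation}\label{g1}
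\E\log|f(W_1+Y)|=\log\|f\|_q+\frac Dq .
\end{equation}
For real $a$, Lemma \ref{follmer} applied to the drift $av$ shows that the
law of $W_1+aY$ has relative entropy at most $a^2D$. The Gibbs variational
inequality, applied to $p\log|f|$, then gives
\begin{equation}\label{g2}
\E\log|f(W_1+aY)|\le\log\|f\|_p+\frac{a^2D}p .
\end{equation}

For each value of $(W_1,Y)$, the function $z\mapsto z^kf(W_1+\zeta(z)Y)$
is a $\BB$-valued polynomial. By \eqref{jensen},
\[
k\log r+\log|f(W_1+Y)|\le\int\log|f(W_1+\zeta(z)Y)|\,d\omega(z).
\]
The integrand is bounded above by a constant multiple of $1+|W_1|+|Y|$, so
we may take expectations and exchange them with the integral. Using
\eqref{g1}, \eqref{g2} and \eqref{zeta2}, we obtain
\[
k\log r+\log\|f\|_q+\frac Dq\le\log\|f\|_p+\frac Dp\int\zeta^2d\omega
=\log\|f\|_p+\frac Dq .
\]
This is the required inequality. Its optimality was shown in
\eqref{extremal}. \qed

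\subsection{Proof of Theorem \ref{onesided}}

Let $f\in\PP_{n,k}$ be nonconstant, and assume without loss of generality
that $\E f=0$. Put $a:=1+k^{1/3}$ and $q:=a/(a-1)$, so that
$2q-1=(a+1)/(a-1)$. By H\"older's inequality and Theorem \ref{cube},
\[
\frac12\|f\|_1=\E\left[f\mathbf 1_{\{f>0\}}\right]\le
\left(\frac{a+1}{a-1}\right)^{k/2}\|f\|_1\,\pr(f>0)^{1/a}.
\]
Moreover,
\[
\frac a2\log\frac{a+1}{a-1}=\sum_{j\ge0}\frac{a^{-2j}}{2j+1}
\le1+\frac1{3(a^2-1)}\le1+\frac{k^{-2/3}}3 .
\]
It follows that
\[
-\log\pr(f>0)\le a\log2+k+\frac{k^{1/3}}3\le k+2k^{1/3}.
\]

For the other direction, let $j:=\lceil k/2\rceil$ and
$P(y):=H_j(y)^2/(y-\xi_j)$. This is a polynomial of degree $2j-1\le k$,
and it is positive exactly when $y>\xi_j$. It is the product of $H_j$ and
a polynomial of lower degree, so $\E P(Z)=0$. With $S_n$ as in Subsection
\ref{sec:cube}, the variables $P(S_n)-\E P(S_n)$ converge in law to
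$P(Z)$, which has no atoms. In particular, $P(S_n)$ is nonconstant for
large $n$, and
\[
\beta_k\le\pr(P(Z)>0)=\pr(Z>\xi_j)\le e^{-\xi_j^2/2}.
\]
By \eqref{zero}, $\xi_j^2/2\ge k-Ck^{1/3}$. \qed

\subsection{Proof of Theorem \ref{tvh}}\label{sec:tvh}

Put $\ell(t):=\log(1/t)/\log\log(1/t)$. We have to show that
$\Delta_{d,K}(t)=t\cdot3^{(1+o(1))\ell(t)}$.

We first prove the upper bound. Let $f_G,f_{G'}\in\FF_d(K)$ satisfy
$\TV(f_G,f_{G'})\le t$. For $|\theta|\le K$, define
\[
g_\theta(x):=\frac{f_G(x+\theta)-f_{G'}(x+\theta)}{\phi(x)}
=\int e^{\langle u-\theta,x\rangle-|u-\theta|^2/2}\,d(G-G')(u).
\]
In Gaussian norms, $\|g_\theta\|_1\le2t$. The component of degree $j$ in
the Hermite expansion of $e^{\langle w,x\rangle-|w|^2/2}$ has $L^2$ norm
$|w|^j/\sqrt{j!}$. Hence the orthogonal projection $P$ of $g_\theta$ onto
the polynomials of degree at most $k$ satisfies
\begin{equation}\label{truncation}
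\|g_\theta-P\|_2\le\eta_k:=2\Big(\sum_{j>k}\frac{(2K)^{2j}}{j!}\Big)^{1/2}.
\end{equation}
Let $k$ be the smallest positive integer with $\eta_k\le t$. Since
$\log(1/\eta_k)\sim\frac12k\log k$, we have $k=(2+o(1))\ell(t)$,
independently of $d$. Theorem \ref{gauss} gives
\[
\|g_\theta\|_2\le3^{k/2}\|P\|_1+t\le3^{k/2}\cdot3t+t\le4t\cdot3^{k/2}.
\]
By Jensen's inequality,
$1/f_{G'}(x)\le\int\phi(x-\theta)^{-1}dG'(\theta)$. Therefore
\[
h^2(f_G,f_{G'})\le\int\frac{(f_G-f_{G'})^2}{f_{G'}}
\le\int\|g_\theta\|_2^2\,dG'(\theta)\le16t^2\,3^k,
\]
which is the upper bound.

For the lower bound it suffices to take $d=1$, since placing the mixing
measures on a coordinate axis of $\rr^d$ changes neither distance. For odd
$k$ and $0<s\le1$, define
\[
\gamma(u):=\phi_s(u)\,\frac{H_k(u/b)}{\sqrt{k!}},\qquad
b^2:=\frac{s(2+s)}{2(1+s)} .
\]
For $s=1$ this is, up to normalization, the perturbation
$\phi(u)H_k(2u/\sqrt3)$ of \cite{KG}. With $v:=s/(1+s)$, we have
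$\phi(x-u)\phi_s(u)=\phi_{1+s}(x)\phi_v(u-vx)$. Applying \eqref{smooth}
with $a=vx/b$ and $\sigma^2=v/b^2=2/(2+s)$ gives
\begin{equation}\label{convolution}
(\phi*\gamma)(x)=\frac{\delta_k\,\psi_k(y)}{\sqrt{2\pi(1+s)}},
\qquad\text{where}\quad
\delta_k:=\left(\frac s{2+s}\right)^{k/2},\quad
y:=x\sqrt{\frac2{1+s}} .
\end{equation}
Since $b^2\ge3s/4$, inequality \eqref{cramer} also gives
\begin{equation}\label{dominated}
|\gamma(u)|\le1.09\,\phi_s(u)e^{u^2/(3s)}\le2\phi_{3s}(u).
\end{equation}

Now let $k$ be large and $s:=1/(k\log^2k)$, so that
\begin{equation}\label{delta}
\log(1/\delta_k)=\frac k2\log\left(1+2k\log^2k\right)\sim\frac12k\log k .
\end{equation}
Let $G_0$ have density $\phi_{3s}$ on $[-K,K]$, with the remaining mass
placed at the origin. Let $G_1$ be obtained by adding to $G_0$ the signed
density $\frac12\gamma\mathbf 1_{[-K,K]}$. Since $\gamma$ is odd and
satisfies \eqref{dominated}, $G_1$ is a probability measure and
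$G_1\le2G_0$. Write $f_i:=f_{G_i}$. Then
\begin{equation}\label{error}
f_1-f_0=\tfrac12\,\phi*\gamma+e_k,
\end{equation}
where both $\int|e_k|$ and $\sup|e_k|$ are at most
$\int_{|u|>K}\phi_{3s}\le2e^{-K^2/(6s)}$. By \eqref{delta}, this is at
most $\delta_k^2$ for large $k$. From \eqref{convolution} and Lemma
\ref{hermite} we conclude that, for some constant $C_1$,
\begin{equation}\label{tv.small}
\TV(f_0,f_1)\le k^{C_1}\delta_k .
\end{equation}

To bound the Hellinger distance, use Lemma \ref{hermite} with $\rho=1/2$
and consider the $x$ for which $y\in J_k$. For these $x$,
\[
\psi_k(y)\ge k^{-C}3^{k/2}e^{-y^2/8}\ge e^{-Ck}.
\]
Because $\delta_k=o(e^{-Ck})$, the term $e_k$ in \eqref{error} is
negligible there, and
\[
f_1(x)-f_0(x)\ge k^{-C}3^{k/2}\delta_k\,e^{-y^2/8}.
\]
On the same set $sx^2\to0$ uniformly, so
$f_0(x)\le\phi_{1+3s}(x)+\phi(x)\le Ce^{-y^2/4}$. Finally, $f_1\le2f_0$
implies $(\sqrt{f_0}+\sqrt{f_1})^2\le6f_0$. Therefore
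\begin{equation}\label{h.large}
h^2(f_0,f_1)\ge\frac16\int_{\{x:\,y\in J_k\}}\frac{(f_1-f_0)^2}{f_0}\,dx
\ge k^{-C}3^k\delta_k^2 .
\end{equation}

Given a small $t$, let $k$ be the smallest odd integer $k\ge3$ with
$k^{C_1}\delta_k\le t$. By \eqref{delta}, $k=(2+o(1))\ell(t)$ and
$\delta_{k-2}/\delta_k\le k^C$. The minimality of $k$ thus gives
$\delta_k\ge k^{-C}t$. Now \eqref{tv.small} and \eqref{h.large} yield
\[
\Delta_{d,K}(t)\ge k^{-C}3^{k/2}\,t=t\cdot3^{(1+o(1))\ell(t)},
\]
as required. \qed

\subsection{Proof of Theorem \ref{robust}}

By Theorem \ref{tvh}, it is enough to show that, for small $\epsilon$ and
all $N\ge\epsilon^{-3}$,
\begin{equation}\label{modulus}
\tfrac14\Delta_{d,K}(\epsilon)^2\le R_N(\epsilon)\le
\Delta_{d,K}(7\epsilon)^2+2\epsilon^2 .
\end{equation}

The lower bound is the two-point argument of Chen, Gao and Ren \cite{CGR}.
Let $f_0,f_1\in\FF_d(K)$ satisfy $\TV(f_0,f_1)\le\epsilon$. The function
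$(1-\epsilon)\max(f_0,f_1)$ has integral at most one, so it can be
completed to a probability measure. This measure is an
$\epsilon$-contamination of both $f_0$ and $f_1$. By the triangle
inequality, every estimator has risk at least $h^2(f_0,f_1)/4$ at one of
the two.

For the upper bound we use the minimum distance estimator of Yatracos
\cite{Yatracos}. The argument for \eqref{truncation} shows that, for
$f\in\FF_d(K)$, the ratio $f/\phi$ is within $\epsilon/4$ in Gaussian
$L^1$ norm of a polynomial of degree $O(\log(1/\epsilon))$. These
polynomials lie in a ball of radius $2$ in a normed space of dimension
$O(\log^d(1/\epsilon))$. The volume bound for covering numbers then
provides an $\epsilon$-net $f_1,\dots,f_L\in\FF_d(K)$ in total variation
with $\log L=O(\log^{d+1}(1/\epsilon))$.

Let $\pr_N$ be the empirical measure, and let $\hat f$ minimize
\[
T(g):=\max_{i,j}\left|\int_{\{f_i>f_j\}}g-\pr_N\{f_i>f_j\}\right|
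\]
over the net. By Hoeffding's inequality, outside an event of probability
at most $2L^2e^{-2N\epsilon^2}\le\epsilon^2$, each of the empirical
probabilities above is within $\epsilon$ of its mean. In that case, a net
point $f_*$ with $\TV(f_*,f)\le\epsilon$ has $T(f_*)\le3\epsilon$. Hence
$\TV(\hat f,f_*)\le T(\hat f)+T(f_*)\le6\epsilon$, and so
$\TV(\hat f,f)\le7\epsilon$. Since $h^2\le2$ always, \eqref{modulus}
follows. \qed

\begin{thebibliography}{99}
\bibitem{MO}
MathOverflow. What is the minimal $C_k$, such that every
$f\colon\{-1,1\}^n\to\rr$ of degree at most $k$ satisfies
$\|f\|_2\le C_k\|f\|_1$?
\end{thebibliography}

\end{document}
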